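\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Variational characterization of the Hip-Hop orbit in the four-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Chenciner and Venturelli (2000 {\it Celestial Mech. Dynam. Astronom.} {\bf 77} 139--152) asked which motion of four equal masses in space has the least action among all loops with $q(t+\pi)=-q(t)$. By imposing an extra symmetry of order four they obtained a candidate, the ``Hip-Hop''.

We prove that the Hip-Hop is the absolute minimizer, and that it is unique up to isometries, time shifts and relabelling. We also determine the minimizer when $-\mathrm{Id}$ is replaced by any orthogonal map without a nonzero fixed vector. These minimizers form a continuous family from the rotating square to the Hip-Hop. The obstacle is that a competing loop need not be symmetric at any instant. We construct a comparison orbit by the strong force and scaling method which Shibayama (2014 {\it Arch. Ration. Mech. Anal.} {\bf 214} 77--98) used for the super-eight, and we compare it with all other loops by a rearrangement of arbitrary tetrahedra. The proof needs no computer.
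\end{abstract}

\section{Main result}

A $2\pi$-periodic loop of configurations has the Italian symmetry if $q(t+\pi)=-q(t)$. This is the simplest constraint which makes the action of the $N$-body problem coercive \cite{CZ}. In the plane its minimizers are relative equilibria \cite{CD}. Four equal masses in $\mathbb{R}^3$ are the first case where this description fails: the best shape is the regular tetrahedron, which has no relative equilibrium motion in $\mathbb{R}^3$.

Chenciner and Venturelli \cite{CV} raised the problem of finding the minimizer in this case, and showed that it is not homographic. They then restricted the action to loops whose configuration is, at every instant, of the form
\begin{equation}\label{anti}
q_k=\bigl(i^k w,\ (-1)^k z\bigr)\in\mathbb{C}\times\mathbb{R}=\mathbb{R}^3,\qquad k=1,2,3,4 .
\end{equation}
A minimizer of the restricted problem is a non-planar collision-free solution, called the Hip-Hop. Later Chenciner \cite{C02} used Marchal's theorem \cite{Marchal} to show that the unrestricted minimizers are also collision-free and non-planar. The Hip-Hop is the expected answer, but to our knowledge it has remained open whether the unrestricted minimizers have the form \eqref{anti}, and whether they are unique. Uniqueness and extra symmetry of minimizers are the two global questions which Chenciner described as out of reach in \cite[p.~291]{C02}.

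Earlier work on such questions falls into three groups.
\begin{description}
\item[Sharp inequalities]
A convexity inequality for the potential is combined with a Poincar\'e inequality with constant coefficients \cite{CD, BT, CF}. This identifies the minimizer when it is a relative equilibrium.

\item[Symmetric subsystems]
Many solutions of the form \eqref{anti}, and their analogues for more bodies, are known \cite{TV, BCPS, HOQY}. They are not compared with loops of other forms. Chenciner and F\'ejoz \cite{CF} studied the family which branches from the rotating square and followed it numerically as far as the Hip-Hop.

\item[Computer-assisted calibration]
Stavriianov \cite{St} has recently proved with interval arithmetic that the figure-eight is the unique minimizer in its full symmetry class. That result does not address extra symmetry.
\end{description}

We exclude collisions as in Shibayama's existence proof for the super-eight \cite{Sh}. He adds a strong force and rescales a developing collision, following Tanaka \cite{T93}; the limit orbit then turns further than a minimizer is allowed to. In the borderline case he rearranges the particles so that the kinetic energy is kept and the potential is lowered. We use the first device to construct a solution of the form \eqref{anti} which turns by at most $\pi$ in a half period, whose height keeps one sign there, and whose distance from collision is bounded uniformly in the parameters. These properties yield two sharp Poincar\'e inequalities with time-dependent coefficients. We then compare this solution with an arbitrary loop by a rearrangement which resembles the second device. The inequality behind this comparison, and the estimate which allows us to apply it, are the new ingredients.

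We now fix the notation. The equations of motion are
\begin{equation}\label{4bd}
\ddot q_k=-\sum_{j\ne k}\frac{q_k-q_j}{|q_k-q_j|^3},\qquad q_k\in\mathbb{R}^3,\quad k=1,2,3,4 .
\end{equation}
Put $\mathcal{X}=\{q\in(\mathbb{R}^3)^4\mid \sum q_k=0\}$, $r_{jk}=|q_j-q_k|$ and $U(q)=\sum_{j<k}r_{jk}^{-1}$. For $0<\theta\le\pi$ let
\[ R_\theta(w,z)=(e^{i\theta}w,-z). \]
Every orthogonal map of $\mathbb{R}^3$ without a nonzero fixed vector is conjugate to some $R_\theta$, and $R_\pi=-\mathrm{Id}$. We minimize
\[ \mathcal{A}(q)=\int_0^\pi \frac12\sum_{k=1}^4|\dot q_k|^2+U(q)\,dt \]
on
\[ \Lambda_\theta=\{q\in H^1_{\rm loc}(\mathbb{R},\mathcal{X})\mid q_k(t+\pi)=R_\theta q_k(t),\ k=1,2,3,4\}. \]
Collisions are allowed in $\Lambda_\theta$. Finally let
\[ \theta_0=\pi\sqrt{\frac{4+\sqrt2}{8}}\approx 0.823\,\pi . \]

\begin{theorem}\label{main}
For each $\theta\in(0,\pi]$ there is a collision-free solution $q^\theta\in\Lambda_\theta$ of \eqref{4bd} of the form \eqref{anti} with the following properties.
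\begin{enumerate}
\item[(i)] $q^\theta$ minimizes $\mathcal{A}$ on $\Lambda_\theta$. Every minimizer is obtained from $q^\theta$ by a time shift, a relabelling of the bodies and a constant orthogonal map commuting with $R_\theta$.
\item[(ii)] $w(-t)=\overline{w(t)}$ and $z(-t)=-z(t)$. If $\theta\le\theta_0$, then $q^\theta$ is a uniformly rotating square. If $\theta>\theta_0$, then $0<z^2<\frac{9}{10}|w|^2$ on $(0,\pi)$.
\item[(iii)] The map $\theta\mapsto q^\theta$ is continuous from $(0,\pi]$ to $C^2([0,\pi],\mathcal{X})$.
\end{enumerate}
\end{theorem}

For $\theta=\pi$ this says that the Hip-Hop is unique and is the absolute minimizer under the Italian symmetry. Part (iii) proves that it is joined to the rotating square by a continuous family of relative periodic solutions, each of them an absolute minimizer.

Section 2 defines the comparison orbits, which we call normal solutions. Section 3 constructs them in the presence of a strong force, and Section 4 removes that force. Section 5 bounds their height. In Section 6 we compare them with all other loops and prove the theorem. Two elementary computations are postponed to Appendices A and B.

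\section{Symmetry and normal solutions}

For a configuration \eqref{anti} write $\rho=|w|$ and $\zeta=z/\rho$. The two distances $r_{13},r_{24}$ equal $2\rho$, and the other four equal $\sqrt{2\rho^2+4z^2}$. Hence $U$ equals
\[ V(\rho,z)=\frac{4}{\sqrt{2\rho^2+4z^2}}+\frac1\rho . \]
Define
\begin{equation}\label{ab}
f(\zeta)=\Bigl(\frac12+\zeta^2\Bigr)^{-3/2}\in(0,2\sqrt2],\qquad
a=\frac{1+f(\zeta)}{4\rho^3},\qquad b=\frac{f(\zeta)}{2\rho^3}.
\end{equation}
Then
\begin{equation}\label{euler}
\partial_\rho V=-4a\rho,\qquad \partial_zV=-4bz,\qquad V=4(a\rho^2+bz^2).
\end{equation}

The elements of $\Lambda_\theta$ of the form \eqref{anti} correspond to
\[ \Gamma_\theta=\{(w,z)\in H^1_{\rm loc}(\mathbb{R},\mathbb{C}\times\mathbb{R})\mid w(t+\pi)=e^{i\theta}w(t),\ z(t+\pi)=-z(t)\}. \]
For $0\le\varepsilon\le1$ consider on $\Gamma_\theta$ the functional
\[ \mathcal{J}^\varepsilon(w,z)=\int_0^\pi 2|\dot w|^2+2\dot z^2+V(\rho,z)+\frac{2\varepsilon}{\rho^2}\,dt . \]
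Its Euler--Lagrange equations are
\begin{equation}\label{red}
\ddot w=-(a+\varepsilon\rho^{-4})\,w,\qquad \ddot z=-bz .
\end{equation}
The functional $\mathcal{J}^0$ is the restriction of $\mathcal{A}$, and substitution of \eqref{anti} into \eqref{4bd} gives \eqref{red} with $\varepsilon=0$.

Along an element of $\Gamma_\theta$ with $w$ nowhere zero, $a$ and $b$ are $\pi$-periodic functions of $t$. For a scalar or vector valued function $\xi$ we put
\[ Q_a(\xi)=\int_0^\pi|\dot\xi|^2-a|\xi|^2\,dt,\qquad Q_b(\xi)=\int_0^\pi|\dot\xi|^2-b|\xi|^2\,dt . \]

\begin{definition}
A $C^2$ solution $(w,z)\in\Gamma_\theta$ of \eqref{red} with $w$ nowhere zero is a normal solution for $(\theta,\varepsilon)$ if
\begin{enumerate}
\item[(N1)] $w=\rho e^{i\varphi}$ with $\varphi$ continuous, $\varphi(0)=0$ and $\varphi(\pi)=\theta$;
\item[(N2)] $z\ge0$ on $[0,\pi]$;
\item[(N3)] $Q_b(\xi)\ge0$ for all $\xi\in H^1_0(0,\pi)$.
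\end{enumerate}
\end{definition}

For a normal solution, $\ell=\rho^2\dot\varphi$ is a positive constant and $\varphi(t+\pi)=\varphi(t)+\theta$. Since $z(\pi)=-z(0)$, (N2) gives $z(0)=z(\pi)=0$. A zero of $z$ in $(0,\pi)$ would be a double zero, so either $z\equiv0$ or $z>0$ on $(0,\pi)$.

Condition (N1) gives the horizontal counterpart of (N3).

\begin{proposition}\label{p:wirt}
Let $(w,z)$ be a normal solution for $(\theta,0)$. Suppose that $\xi\in H^1_{\rm loc}(\mathbb{R},\mathbb{C})$ satisfies $\xi(t+\pi)=e^{i\beta}\xi(t)$, where $\beta=\theta$ or $\beta=\pi$. Then $Q_a(\xi)\ge0$. If $Q_a(\xi)=0$, then
\[ \xi\in\mathbb{C}w\quad(\beta=\theta<\pi),\qquad \xi=0\quad(\theta<\beta=\pi),\qquad \xi\in\mathbb{C}w+\mathbb{C}\bar w\quad(\theta=\pi). \]
\end{proposition}
\begin{proof}
We use Jacobi's substitution $\xi=\rho\psi$. We have
\[ |\dot\xi|^2=\rho^2|\dot\psi|^2+\dot\rho\,\frac{d}{dt}(\rho|\psi|^2),\qquad \ddot\rho=-a\rho+\ell^2\rho^{-3}. \]
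Since $\rho$ and $|\psi|$ are $\pi$-periodic, integration by parts gives
\[ Q_a(\xi)=\int_0^\pi\rho^2|\dot\psi|^2-\frac{\ell^2}{\rho^2}|\psi|^2\,dt
=\ell\int_0^\theta\Bigl|\frac{d\psi}{d\varphi}\Bigr|^2-|\psi|^2\,d\varphi . \]
Expand $\psi$ in the functions $\exp(i(\beta+2\pi m)\varphi/\theta)$, $m\in\mathbb{Z}$. All the frequencies have absolute value at least $1$. The frequency $1$ occurs only if $\beta=\theta$, and the frequency $-1$ only if $\beta=\theta=\pi$. The assertions follow from Parseval's identity.
\end{proof}

\section{The existence of the approximate solutions}

\begin{proposition}\label{p:eps}
For $0<\theta\le\pi$ and $0<\varepsilon\le1$ there is a normal solution for $(\theta,\varepsilon)$ with $\mathcal{J}^0(w,z)<8\pi$.
\end{proposition}
\begin{proof}
On $\Gamma_\theta$ we have
\begin{equation}\label{coer}
|1-e^{i\theta}|\,|w(t)|\le\sqrt\pi\,\|\dot w\|_{L^2(0,\pi)},\qquad 2|z(t)|\le\sqrt\pi\,\|\dot z\|_{L^2(0,\pi)} .
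\end{equation}
Thus $\mathcal{J}^\varepsilon$ is coercive. It is weakly lower semicontinuous by Fatou's lemma, so it has a minimizer $(w,z)$. The test path $(e^{i\theta t/\pi},0)$ gives
\begin{equation}\label{test}
\mathcal{J}^0(w,z)\le\mathcal{J}^\varepsilon(w,z)\le\mathcal{J}^1(e^{i\theta t/\pi},0)\le(5+2\sqrt2)\pi<8\pi .
\end{equation}
As usual for a strong force \cite{Gordon}, the inequality $|\dot w|^2+\varepsilon\rho^{-2}\ge2\sqrt\varepsilon\,|\frac{d}{dt}\log\rho|$ shows that $w$ has no zero. Hence every minimizer is a smooth solution of \eqref{red}.

The function $z$ has a zero, which we move to $t=0$. Replace $z$ by the antiperiodic function which equals $|z|$ on $[0,\pi]$. This reflection does not change $\mathcal{J}^\varepsilon$, so we obtain a minimizer with (N2).

Write $w=\rho e^{i\varphi}$ and rotate so that $\varphi(0)=0$. Then $\varphi(t+\pi)=\varphi(t)+\Theta$ with $\Theta\in\theta+2\pi\mathbb{Z}$, and therefore $|\Theta|\ge\theta$. Replacing $\varphi$ by $(\theta/\Theta)\varphi$ keeps us in $\Gamma_\theta$ and does not increase $\mathcal{J}^\varepsilon$. So we may also assume (N1).

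It remains to check (N3). If $z>0$ on $(0,\pi)$, then $\ddot z=-bz$ gives
\[ Q_b(\xi)=\int_0^\pi z^2\Bigl(\frac{d}{dt}\frac{\xi}{z}\Bigr)^2dt\ge0\qquad(\xi\in C_c^\infty(0,\pi)), \]
and (N3) follows by density. If $z\equiv0$, extend $\xi\in H^1_0(0,\pi)$ antiperiodically. Then
\[ \mathcal{J}^\varepsilon(w,s\xi)=\mathcal{J}^\varepsilon(w,0)+2s^2Q_b(\xi)+o(s^2)\qquad(s\to0), \]
and (N3) follows from minimality.
\end{proof}

\section{Elimination of collisions}

For a single $\theta$, collisions of a minimizer could also be excluded by the averaging method \cite{Marchal, FT}. We need a bound which survives when both $\varepsilon$ and $\theta$ vary, and we obtain it by scaling as in \cite{T93, Sh}. The double binary collision $w=0$, $z\neq0$ and the total collision $w=z=0$ are treated together.

\begin{proposition}\label{p:col}
There is $\delta>0$ such that $|w|\ge\delta$ for every normal solution, for all $\theta\in(0,\pi]$ and $\varepsilon\in[0,1]$.
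\end{proposition}

\begin{lemma}\label{l:energy}
A normal solution satisfies $|\dot w|^2\le 2\rho^2(\rho^{-3}+\varepsilon\rho^{-4})$.
\end{lemma}
\begin{proof}
The energy $H=2|\dot w|^2+2\dot z^2-V-2\varepsilon\rho^{-2}$ is constant. By \eqref{red} and \eqref{euler},
\[ \int_0^\pi|\dot w|^2+\dot z^2\,dt=\int_0^\pi\frac V4+\frac{\varepsilon}{\rho^2}\,dt . \]
Hence $\pi H=-\frac12\int_0^\pi V\,dt<0$. Since $V<4/\rho$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:col}]
Suppose that $(w_n,z_n)$ are normal solutions for $(\theta_n,\varepsilon_n)$ and that
\[ \delta_n=\min|w_n|=|w_n(t_n)|\to0 . \]
Define
\[ \mu_n=(\delta_n^{-3}+\varepsilon_n\delta_n^{-4})^{-1/2}\to0,\qquad x_n(s)=\frac{w_n(t_n+\mu_ns)}{w_n(t_n)} . \]
This time scale covers all possible limits of $\varepsilon_n/\delta_n$ at once. We have $x_n(0)=1$ and $|x_n|\ge1$, and $|x_n'(0)|^2\le2$ by Lemma \ref{l:energy}. Since $\frac14\rho^{-3}\le a\le\rho^{-3}$, equation \eqref{red} becomes
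\[ x_n''=-A_nx_n,\qquad \tfrac14|x_n|^{-4}\le A_n\le1 . \]
Along a subsequence, $x_n\to x$ in $C^1_{\rm loc}(\mathbb{R})$ and $A_n\to A$ weakly-$*$ in $L^\infty(\mathbb{R})$. The limit satisfies
\[ x''=-Ax,\qquad A\ge\tfrac14|x|^{-4}>0\ \text{ a.e.},\qquad x(0)=1,\qquad |x|\ge1 . \]

Suppose that $y=\mathrm{Re}(\bar\omega x)$ is nonnegative on $\mathbb{R}$ for some unit complex number $\omega$. Then $y''=-Ay\le0$. A nonnegative concave function on $\mathbb{R}$ is constant, so $Ay=0$ and $y\equiv0$.

By (N1), the argument of $x_n$ varies by $\theta_n\le\pi$ on the interval $|s|\le\pi/(2\mu_n)$. Hence $x(\mathbb{R})$ lies in a closed half-plane bounded by a line through $0$. By the preceding paragraph it lies on that line. Since $x(0)=1$ and $|x|\ge1$, the function $x$ is real and $x\ge1$. The preceding paragraph with $\omega=1$ now gives a contradiction.
\end{proof}

\begin{proposition}\label{p:limit}
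Let $(w_n,z_n)$ be normal solutions for $(\theta_n,\varepsilon_n)$ with $\mathcal{J}^0(w_n,z_n)<8\pi$, where $\theta_n\to\theta\in(0,\pi]$ and $0\le\varepsilon_n\to0$. Then a subsequence converges in $C^2_{\rm loc}(\mathbb{R})$ to a normal solution for $(\theta,0)$. In particular a normal solution for $(\theta,0)$ exists for each $\theta\in(0,\pi]$.
\end{proposition}
\begin{proof}
By \eqref{coer} the sequence is uniformly bounded, and $|w_n|\ge\delta$ by Proposition \ref{p:col}. By \eqref{red} it is bounded in $C^3$, so a subsequence converges in $C^2_{\rm loc}$. The equations and (N1)--(N3) pass to the limit. For the last assertion use the solutions of Proposition \ref{p:eps} with $\varepsilon_n=1/n$.
\end{proof}

From now on $\varepsilon=0$.

\section{Estimate of the height}

The comparison in Section 6 fails for very tall configurations. We therefore need the following bound.

\begin{proposition}\label{p:height}
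Every normal solution for $(\theta,0)$ satisfies $z^2<\frac9{10}\rho^2$.
\end{proposition}

We use the classical variables of Clairaut. Take $\varphi$ as the independent variable, denote $d/d\varphi$ by a prime, and put $p=4\ell^2/\rho$. From
\[ p'=-4\ell\dot\rho,\qquad \zeta'=\frac{\dot z\rho-z\dot\rho}{\ell},\qquad \ddot\rho=-a\rho+\frac{\ell^2}{\rho^3},\qquad \ddot z=-bz \]
and \eqref{ab} we get
\begin{equation}\label{binet}
p''+p=1+f(\zeta),\qquad \zeta''+\Bigl(1+\frac{f(\zeta)-1}{p}\Bigr)\zeta=0 .
\end{equation}
The function $p$ has period $\theta$, and $\zeta(0)=\zeta(\theta)=0$. Put
\[ M=\max|\zeta|,\quad p_-=\min p,\quad p_+=\max p,\quad F_-=1+f(M),\quad F_+=1+2\sqrt2 . \]

\begin{lemma}\label{l:p}
$F_-\le p_-\le p_+\le F_+$ and $p_+-p_-\le(\sqrt2-1)(F_+-F_-)$.
\end{lemma}
\begin{proof}
The function $F=p''+p$ takes its values in $[F_-,F_+]$. Integration by parts gives
\[ p(\varphi)=\frac{1}{2\sin(\theta/2)}\int_0^\theta\cos\Bigl(s-\frac\theta2\Bigr)F(\varphi+s)\,ds . \]
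The kernel has integral $1$, and it is nonnegative because $\theta\le\pi$. This proves the first claim.

If $p'(\varphi_0)=0$, then
\[ p(\varphi_0+s)=p(\varphi_0)\cos s+\int_0^s\sin(s-y)F(\varphi_0+y)\,dy . \]
For $|s|\le\pi$ the integral lies between $F_-(1-\cos s)$ and $F_+(1-\cos s)$. Choose a maximum point and a minimum point of $p$ at distance $2s\le\theta/2$, and compute $p$ at their midpoint from both sides. We obtain
\[ p_+\cos s+F_-(1-\cos s)\le p_-\cos s+F_+(1-\cos s). \]
Since $s\le\pi/4$, the second claim follows.
\end{proof}

\begin{lemma}\label{l:square}
A normal solution for $(\theta,0)$ with $z\equiv0$ exists if and only if $\theta\le\theta_0$. It is a uniformly rotating square.
\end{lemma}
\begin{proof}
If $z\equiv0$, then $F_-=F_+$, so $\rho$ is constant by Lemma \ref{l:p}. Thus $w=\rho e^{i\theta t/\pi}$. This path solves \eqref{red} exactly when $a=(\theta/\pi)^2$, which determines $\rho$. In that case $b=8a/(4+\sqrt2)=(\theta/\theta_0)^2$. Condition (N3) holds if and only if $b\le1$.
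\end{proof}

Put $\lambda=p_+/p_-$, and define for $0\le x\le1$
\[ K(x)=\max\bigl\{\lambda\,(f(M\sqrt x)-1),\ f(M\sqrt x)-1\bigr\}. \]

\begin{lemma}\label{l:I}
If $z\not\equiv0$, then
$\displaystyle I:=\int_0^{\pi/2}K(\sin^2\beta)\sin^2\beta\,d\beta\ge0$.
\end{lemma}
\begin{proof}
Since $p\ge1$ and $f>0$, the coefficient of $\zeta$ in \eqref{binet} is positive. Hence $\zeta$ is strictly concave on $[0,\theta]$. It increases from $0$ to $M$ on one subinterval and decreases to $0$ on the other. Moreover
\[ \frac{f(\zeta)-1}{p}\le\frac{K(\zeta^2/M^2)}{p_+}. \]
On each subinterval write $\zeta=M\sin\alpha$ with $0\le\alpha\le\pi/2$. Multiplying the equation for $\zeta$ by $2\zeta'$ and integrating from the maximum point, we get for $\alpha<\pi/2$
\[ 0<\zeta'^2\le M^2\cos^2\alpha\,(1+m(\alpha)),\qquad
m(\alpha)=\frac{1}{p_+\cos^2\alpha}\int_\alpha^{\pi/2}K(\sin^2\beta)\sin2\beta\,d\beta . \]
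So each subinterval has length at least
\[ \int_0^{\pi/2}\frac{d\alpha}{\sqrt{1+m(\alpha)}}\ge\frac\pi2-\frac12\int_0^{\pi/2}m(\alpha)\,d\alpha=\frac\pi2-\frac{I}{p_+}. \]
The last equality follows from Fubini's theorem and $\tan\beta\sin2\beta=2\sin^2\beta$. The two lengths add up to $\theta\le\pi$, and hence $I\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:height}]
Suppose that $M^2\ge9/10$. The function $f(M\sqrt x)=(\frac12+M^2x)^{-3/2}$ is convex in $x$, and so is $K$. Thus $K$ lies below its piecewise linear interpolant at the points $j/4$, and
\[ I\le\sum_{j=0}^4W_jK(j/4) \]
with the positive weights $W_j$ computed in Appendix B. The bounds obtained there are
\[
\begin{array}{c|ccccc}
j&0&1&2&3&4\\ \hline
W_j&<0.018&<0.072&<0.128&>0.243&>0.324\\
f(M\sqrt{j/4})-1&<1.83&<0.62&<0.08&<-0.21&<-0.39
\end{array}
\]

If $M^2\le2$, then $F_->1.25$, and Lemma \ref{l:p} gives $\lambda<1+0.415\cdot2.58/1.25<1.9$. Therefore
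\begin{align*}
I&<1.9\,(0.018\cdot1.83+0.072\cdot0.62+0.128\cdot0.08)-0.243\cdot0.21-0.324\cdot0.39\\
&<0.167-0.177<0 .
\end{align*}
If $M^2>2$, we use $\lambda\le F_+<4$. In this case $K(j/4)\le0$ for $j\ge1$ and $K(1)<-0.74$, so
\[ I<4\cdot0.018\cdot1.83-0.324\cdot0.74<0 . \]
Both cases contradict Lemma \ref{l:I}.
\end{proof}

\section{Elimination of non-symmetric minimizers}

Let
\[ \Sigma=\Bigl\{\nu\in\mathbb{R}^4\ \Big|\ \sum\nu_k=0,\ \sum\nu_k^2=1\Bigr\},\qquad \nu^*_k=\frac{(-1)^k}{2}. \]
Given $\nu\in\Sigma$, we split $q\in\mathcal{X}$ into
\begin{equation}\label{split}
v=\sum_k\nu_kq_k\in\mathbb{R}^3,\qquad u=(u_1,\dots,u_4),\quad u_k=q_k-\nu_kv .
\end{equation}
This splitting is orthogonal: $\sum|q_k|^2=|u|^2+|v|^2$, and the same holds for velocities. If $q$ has the form \eqref{anti} and $\nu=\nu^*$, then $u_k=(i^kw,0)$ and $v=(0,2z)$. In general we treat $u$ as the horizontal part and $v$ as the vertical part, although they need not point in these directions.

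\paragraph{Rearrangement of a configuration}

\begin{proposition}\label{p:rearr}
Let $\rho>0$ and $z^2\le\frac9{10}\rho^2$, and define $a,b$ by \eqref{ab}. For all $q\in\mathcal{X}$ and $\nu\in\Sigma$,
\begin{equation}\label{key}
U(q)+\frac12\bigl(a|u|^2+b|v|^2\bigr)\ge\frac32V(\rho,z).
\end{equation}
If equality holds and $a\ne b$, then $|\nu_k|=1/2$ for all $k$. For $\nu=\nu^*$, equality holds if and only if $q$ has the same mutual distances as the configuration \eqref{anti} with $|w|=\rho$.
\end{proposition}

When $2\rho=|u|$ and $2z=|v|$, inequality \eqref{key} reads $U(q)\ge V(\rho,z)$ by \eqref{euler}. Thus, within the stated range, rearranging a tetrahedron into the form \eqref{anti} with the same $|u|$ and $|v|$ does not increase the potential. As in \cite{BT}, the proof starts from the convexity of $1/r$ as a function of $r^2$. It is completed by the following lemma, which is proved in Appendix A.

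\begin{lemma}\label{l:six}
Let $-\frac14\le\eta<1$, $\nu\in\Sigma$ and $c_{jk}=-4\nu_j\nu_k$. Then $1+\eta c_{jk}>0$ for $j<k$, and
\[ \sum_{j<k}(1+\eta c_{jk})^{1/3}\ge4(1+\eta)^{1/3}+2(1-\eta)^{1/3}. \]
If $\eta\ne0$, equality holds only when $|\nu_k|=1/2$ for all $k$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:rearr}]
Put
\[ \eta=\frac{b-a}{a}=\frac{f(\zeta)-1}{f(\zeta)+1}. \]
Since $f(\zeta)\ge(7/5)^{-3/2}>3/5$, we have $-\frac14<\eta<1$. The identities
\[ \sum_k|q_k|^2=\frac14\sum_{j<k}r_{jk}^2,\qquad |v|^2=-\sum_{j<k}\nu_j\nu_kr_{jk}^2 \]
give
\[ a|u|^2+b|v|^2=\sum_{j<k}\sigma_{jk}r_{jk}^2,\qquad \sigma_{jk}=\frac a4(1+\eta c_{jk})>0 . \]
For $\sigma>0$ we have $\frac1r+\frac12\sigma r^2\ge\frac32\sigma^{1/3}$, with equality only at $r=\sigma^{-1/3}$. By Lemma \ref{l:six}, the left side of \eqref{key} is therefore at least
\[ \frac32\sum_{j<k}\sigma_{jk}^{1/3}\ge\frac32\left[4\Bigl(\frac{a(1+\eta)}4\Bigr)^{1/3}+2\Bigl(\frac{a(1-\eta)}4\Bigr)^{1/3}\right]. \]
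By \eqref{ab},
\[ \frac{a(1+\eta)}4=(2\rho^2+4z^2)^{-3/2},\qquad \frac{a(1-\eta)}4=(2\rho)^{-3}, \]
so the bracket equals $V(\rho,z)$. The first statement on equality comes from Lemma \ref{l:six}. For $\nu=\nu^*$ we have $c_{13}=c_{24}=-1$ and $c_{jk}=1$ for the other pairs. Then the numbers $\sigma_{jk}^{-1/3}$ are exactly the mutual distances of \eqref{anti}, which gives the second statement.
\end{proof}

We now prove Theorem \ref{main}. Fix $\theta\in(0,\pi]$ and a normal solution $(w,z)$ for $(\theta,0)$, which exists by Proposition \ref{p:limit}. Let $q^\theta$ be the corresponding solution of \eqref{4bd}. Below, $a$, $b$ and $V$ are evaluated along $(w,z)$.

\paragraph{Comparison of the actions}
Let $q\in\Lambda_\theta$. Since $\det R_\theta=-1$, the oriented volume
\[ \det(q_1-q_4,\ q_2-q_4,\ q_3-q_4) \]
takes opposite values at $t$ and $t+\pi$. So the four bodies are coplanar at some time. The action is invariant under time shifts, and we may assume that this time is $0$. Four coplanar points are affinely dependent, so there is $\nu\in\Sigma$ with $\sum\nu_kq_k(0)=0$.

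Apply the splitting \eqref{split} with this fixed $\nu$ at all times. Then
\[ v(0)=v(\pi)=0,\qquad u_k(t+\pi)=R_\theta u_k(t), \]
and
\begin{equation}\label{cal}
\begin{split}
\mathcal{A}(q)-\frac32\int_0^\pi V\,dt={}&\frac12Q_a(u)+\frac12Q_b(v)\\
&+\int_0^\pi\Bigl[U(q)+\frac12\bigl(a|u|^2+b|v|^2\bigr)-\frac32V\Bigr]dt .
\end{split}
\end{equation}
The first term on the right is nonnegative by Proposition \ref{p:wirt}, applied to the horizontal and the vertical component of each $u_k$. The second is nonnegative by (N3). The integrand of the third is nonnegative by Propositions \ref{p:height} and \ref{p:rearr}.

For $q=q^\theta$ we can take $\nu=\nu^*$. Then the first two terms vanish by \eqref{red}, and the third vanishes by Proposition \ref{p:rearr}. Consequently
\[ \mathcal{A}(q)\ge\frac32\int_0^\pi V\,dt=\mathcal{A}(q^\theta)\qquad\text{for all }q\in\Lambda_\theta . \]

\paragraph{The case of equality}
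Let $q$ be a minimizer, shifted in time as above. Then $Q_a(u)=Q_b(v)=0$, and equality holds in \eqref{key} for almost every $t$. Near $t=0$ we have $f(\zeta)>1$, so $a\ne b$ there. Hence $|\nu_k|=1/2$ for all $k$, and after relabelling $\nu=\nu^*$. By Proposition \ref{p:rearr} and continuity,
\begin{equation}\label{dist}
|q_j(t)-q_k(t)|=|q^\theta_j(t)-q^\theta_k(t)|\qquad\text{for all }j,k,t .
\end{equation}

Every element of $\mathcal{X}$ can be written uniquely as
\[ q_k=X\cos\frac{k\pi}2+Y\sin\frac{k\pi}2+(-1)^kZ,\qquad X,Y,Z\in\mathbb{R}^3 . \]
Here $X=u_4$, $Y=u_1$ and $Z=v/2$. For $q^\theta$ these vectors are $(w,0)$, $(iw,0)$ and $(0,z)$. The mutual distances determine their inner products. So \eqref{dist} shows that $X(t),Y(t),Z(t)$ are mutually orthogonal, with lengths $\rho,\rho,|z|$. Note also that exchanging the labels $1$ and $3$ changes only the sign of $Y$.

Suppose first that $\theta<\pi$. By Proposition \ref{p:wirt}, $X=(\omega w,0)$ and $Y=(\omega'w,0)$ with complex constants $\omega,\omega'$. The lengths and the orthogonality give $|\omega|=1$ and $\omega'=\pm i\omega$, and we may take the plus sign. Then $Z$ is vertical. Since $z\equiv0$ or $z>0$ on $(0,\pi)$, we have $Z=(0,\pm z)$ on $[0,\pi]$ with a constant sign. Thus $q_k=Sq_k^\theta$ on $[0,\pi]$, where $S(x,y)=(\omega x,\pm y)$ for $(x,y)\in\mathbb{C}\times\mathbb{R}$.

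Suppose next that $\theta=\pi$. By Lemma \ref{l:square}, $z>0$ on $(0,\pi)$. Each component of $Z$ minimizes $Q_b$ on $H^1_0(0,\pi)$. It therefore solves $\ddot\xi=-b\xi$ with $\xi(0)=0$, and is a multiple of $z$. So $Z=z\,n$ on $[0,\pi]$ for a constant unit vector $n$. By Proposition \ref{p:wirt}, $X=Lw$ for a constant real-linear map $L:\mathbb{C}\to\mathbb{R}^3$. The directions of $w(t)$, $0<t<\pi$, fill an open arc. Hence $|Lw|=|w|$ and $Lw\perp n$ imply that $L$ is an isometry onto the plane $n^\perp$. The vector $Y$ has length $\rho$ and is orthogonal to $X$ and $n$. Thus $Y=\pm L(iw)$ with a constant sign, which we may take to be plus. Again $q_k=Sq_k^\theta$ on $[0,\pi]$, now with $S(x,y)=Lx+yn$.

In both cases $S$ is orthogonal and commutes with $R_\theta$. Hence $q_k=Sq^\theta_k$ on $\mathbb{R}$, which proves (i).

\paragraph{Reversibility and continuity}
We claim that there is only one normal solution for $(\theta,0)$. A second one $(\tilde w,\tilde z)$ also gives a minimizer, by the comparison above. As $\tilde z(0)=0$, we can apply \eqref{cal} to it with $\nu=\nu^*$, without a time shift or relabelling. Then \eqref{dist} and (N2) give $|\tilde w|=\rho$ and $\tilde z=z$. By (N1) both solutions have $\ell=\theta/\int_0^\pi\rho^{-2}dt$ and $\varphi(0)=0$. So $\tilde w=w$.

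The pair $(\overline{w(-t)},-z(-t))$ is also a normal solution, because $-z(-t)=z(\pi-t)$ and $b(-t)=b(\pi-t)$. It therefore equals $(w,z)$. The rest of (ii) follows from the uniqueness, Lemma \ref{l:square} and Proposition \ref{p:height}.

Finally let $\theta_n\to\theta$ in $(0,\pi]$. By minimality and the test path in \eqref{test}, $\mathcal{A}(q^{\theta_n})<8\pi$. By Proposition \ref{p:limit} and the uniqueness, every subsequence of $q^{\theta_n}$ has a further subsequence converging to $q^\theta$ in $C^2([0,\pi],\mathcal{X})$. This gives (iii), and Theorem \ref{main} is proved. \qed

\section*{Appendix A: Proof of Lemma \ref{l:six}}

We first collect some facts on the six numbers $c=c_{jk}$. They lie in $[-1,2]$. Indeed $|\nu_j\nu_k|\le\frac12$, and for instance
\[ 4\nu_1\nu_2\le(\nu_1+\nu_2)^2=\tfrac14(\nu_1+\nu_2-\nu_3-\nu_4)^2\le1 . \]
In particular $1+\eta c>0$.

Put $s_m=\sum_k\nu_k^m$. Since $s_1=0$ and $s_2=1$, Newton's identities in four variables give $s_6=\frac34s_4+\frac13s_3^2-\frac18$. Summing over the six pairs, we get
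\[ \sum c=2,\qquad \sum c^2=8(1-s_4),\qquad \sum c^3=32(s_6-s_3^2)=24s_4-4-\frac{64}3s_3^2 . \]
It follows that
\begin{align*}
D&:=\sum(1-c^2)=8s_4-2=8\sum_k\Bigl(\nu_k^2-\frac14\Bigr)^2,\\
E&:=\sum(c+1)(c-1)^2=4D-\frac{64}3s_3^2 .
\end{align*}
Thus $0\le E\le4D$, and $D=0$ only when all $|\nu_k|=1/2$.

The case $\eta=0$ is trivial. Let $\eta\ne0$ and $g(c)=(1+\eta c)^{1/3}$. We denote divided differences by brackets and put
\[ d_1=-g[-1,1,1],\qquad d_2=-g[-1,1,2], \]
so that $g[-1,1,1,2]=d_1-d_2$. Hermite interpolation at the nodes $-1,1,1,2$ gives, for $c\in[-1,2]$,
\begin{align*}
g(c)={}&g(-1)+g[-1,1](c+1)+d_1(1-c^2)+(d_1-d_2)(c+1)(c-1)^2\\
&+\frac{g^{(4)}(\tilde c)}{24}(c+1)(c-1)^2(c-2)
\end{align*}
with some $\tilde c\in[-1,2]$. Since $g^{(4)}<0$, the last term is nonnegative. Summing over the six pairs, we obtain
\begin{equation}\label{herm}
\sum g(c)-4g(1)-2g(-1)\ge d_1D+(d_1-d_2)E .
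\end{equation}
Here $d_1>0$ because $g''<0$, and $d_1-d_2$ has the sign of $g'''$, which is that of $\eta$.

If $\eta>0$, the right side of \eqref{herm} is at least $d_1D$, and the lemma follows.

If $\eta=-\kappa$ with $0<\kappa\le\frac14$, the right side is at least $(5d_1-4d_2)D$. It remains to show that $5d_1>4d_2$. We have $g(c)=1-\sum_{m\ge1}\gamma_m\kappa^mc^m$ for $|c|<4$, with all $\gamma_m>0$. For $m\ge2$, the divided difference of $c^m$ at $-1,1,x$ is $x^{m-2}+x^{m-4}+\cdots$, ending with $x$ or $1$. Therefore
\[ \frac{5d_1-4d_2}{\kappa^2}=\sum_{m\ge2}\gamma_mN_m\kappa^{m-2},\qquad
N_m=\sum_{\substack{0\le l\le m-2\\ l\equiv m\ (\mathrm{mod}\ 2)}}(5-4\cdot2^l). \]
Since $N_m<0$ for $m\ge3$, this expression decreases in $\kappa$. So it suffices to consider $\kappa=\frac14$. In that case $g'(1)=-g(1)/9$, and the formulas
\[ d_1=\frac{g[-1,1]-g'(1)}{2},\qquad d_2=\frac{g[-1,1]-g[1,2]}{3} \]
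give
\begin{align*}
36(5d_1-4d_2)&=48\Bigl(\frac12\Bigr)^{1/3}-21\Bigl(\frac54\Bigr)^{1/3}-17\Bigl(\frac34\Bigr)^{1/3}\\
&>48\cdot0.7937-21\cdot1.0773-17\cdot0.9086>0.028 .
\end{align*}
This proves Lemma \ref{l:six}. \qed

\section*{Appendix B: Numerical constants}

The weights used in Section 5 are
\[ W_j=\int_0^{\pi/2}\max\{0,\,1-|4\sin^2\beta-j|\}\,\sin^2\beta\,d\beta,\qquad j=0,\dots,4 . \]
The integrands have their corners among $\beta=\pi/6,\pi/4,\pi/3$. Using the primitives
\[ \int\sin^2\beta\,d\beta=\frac\beta2-\frac{\sin2\beta}4,\qquad
\int\sin^4\beta\,d\beta=\frac{3\beta}8-\frac{\sin2\beta}4+\frac{\sin4\beta}{32}, \]
we find
\begin{align*}
W_0&=\frac{5\sqrt3}{16}-\frac\pi6=0.0176\ldots,&
W_1&=\frac12+\frac{5\pi}{24}-\frac{5\sqrt3}8=0.0719\ldots,\\
W_2&=\frac{\sqrt3}2+\frac\pi{12}-1=0.1278\ldots,&
W_3&=\frac12+\frac\pi8-\frac{3\sqrt3}8=0.2431\ldots,\\
W_4&=\frac{3\sqrt3}{16}=0.3247\ldots.
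\end{align*}
Their sum is $\pi/4$, as it must be.

The number $f(M\sqrt{j/4})=(\frac12+\frac14jM^2)^{-3/2}$ does not increase with $M$. At $M^2=9/10$ its values for $j=0,\dots,4$ are
\[ 2.8284\ldots,\qquad 1.6199\ldots,\qquad 1.0799\ldots,\qquad 0.7851\ldots,\qquad 0.6036\ldots. \]
At $M^2=2$ we have $f(M/2)=1$ and $f(M)=0.2529\ldots$. These values give the remaining bounds in the proof of Proposition \ref{p:height}.

\end{document}
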